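\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}[1]{\{0,1\}^{#1}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\hM}{\widehat{\mathbf{M}}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\est}{e_{\mathsf{st}}}
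\newcommand{\eacc}{e_{\mathsf{acc}}}

\title{Reusable Samplers for Regular Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Hoza, Lyu, Tal and Wu (FOCS 2023) and Chattopadhyay and Liao (ITCS 2024) constructed weighted pseudorandom generators (WPRGs) for regular read-once branching programs (ROBPs) of length $n$ and width $w$. After refinements by Cheng and Wu (SODA 2026) and by Chen and Ta-Shma (2025), the best known seed length for error $\eps$ is
\[O\Big(\log(n)\Big(\log(w)+\log\log(n)+\sqrt{\log(1/\eps)}\Big)+\log(1/\eps)\Big).\]

In this work, we obtain the following explicit generators for regular ROBPs of width $w\le\log^{0.99}(n)$:
\begin{itemize}
\item A WPRG with seed length
\[O\Bigg(\log(n)\Bigg(1+\sqrt{\frac{\log(1/\eps)}{\log\log(n)}}\Bigg)+\log(1/\eps)\Bigg).\]
\item An \emph{unweighted} generator with seed length $O\big(\log(n)\,(1+\log(1/\eps)/\log\log(n))\big)$. This is the optimal $O(\log n)$ for $\eps\ge1/\polylog(n)$, and it is $O(\log^2(n)/\log\log(n))$ for $\eps=1/\poly(n)$.
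\end{itemize}
Both are based on a Nisan-style tree of large arity in which all levels share the long seed of one sampler.

We also prove that WPRGs for permutation ROBPs of unbounded width with one accept state need seed length $\Omega(\log(n)\sqrt{\log(1/\eps)})$ when $(\log\log n)^2\le\log(1/\eps)\le n^{1/4}$. Thus the term that we improve for narrow programs is tight in that model.
\end{abstract}

\section{Introduction}
How many random bits does it take to fool every algorithm that has little memory? The standard way to study this question is through read-once branching programs, which describe how such an algorithm acts on its random bits.

\begin{definition}[ROBPs]
An ROBP $B$ of length $n$ and width $w$ over an alphabet $\Lambda$ consists of transition functions $B_1,\dots,B_n:[w]\times\Lambda\to[w]$, a start state $s_0\in[w]$ and a set of accept states. On input $x\in\Lambda^n$ it visits the states $s_i=B_i(s_{i-1},x_i)$, and $B(x)\in\{0,1\}$ indicates whether $s_n$ accepts. The alphabet is $\{0,1\}$ unless we say otherwise.
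\end{definition}

\begin{definition}[PRGs]
A function $G:\bits{d}\to\bits{n}$ is an \emph{$\eps$-PRG} for a class $\mathcal F$ of functions on $\bits n$ if $\abs{\Ex_z[f(G(z))]-\Ex_x[f(x)]}\le\eps$ for all $f\in\mathcal F$, where $z$ and $x$ are uniform. Its \emph{seed length} is $d$, and it is \emph{explicit} if it is computable in space $O(d)$.
\end{definition}

A random function achieves seed length $O(\log(nw/\eps))$ for ROBPs. Nisan \cite{Nis92} gave an explicit PRG with seed length $O(\log(n)\log(nw/\eps))$, and Impagliazzo, Nisan and Wigderson \cite{INW94} matched it with an expander-based construction. A proof of $\mathbf{BPL}=\mathbf{L}$ was recently announced \cite{Ope26}, but it does not proceed through a PRG, and no explicit PRG with seed length $o(\log^2 n)$ is known even for width $4$ (see \cite{CDG26}).

\subsection{Weighted PRGs}
Braverman, Cohen and Garg \cite{BCG20} found that small error becomes much cheaper if seeds may carry signed weights.

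\begin{definition}[WPRGs]
A pair $G:\bits d\to\bits n$, $\rho:\bits d\to\mathbb R$ is an \emph{$\eps$-WPRG} for $\mathcal F$ if $\abs{\Ex_z[\rho(z)f(G(z))]-\Ex_x[f(x)]}\le\eps$ for all $f\in\mathcal F$. It is explicit if $G$ and $\rho$ are computable in space $O(d)$.
\end{definition}

Their construction was simplified and improved in \cite{CL20,CDRST21,PV21,Hoz21}. We will use the following form of the result.

\begin{theorem}[\cite{Hoz21}]\label{thm:hoza}
For all $n,w,\eps$ there is an explicit $\eps$-WPRG for ROBPs of length $n$ and width $w$ with seed length $O(\log(n)\log(nw)+\log(1/\eps))$.
\end{theorem}

\subsection{Regular branching programs}
\begin{definition}[Regular and permutation ROBPs]
An ROBP over $\{0,1\}$ is \emph{regular} if $|B_i^{-1}(s)|=2$ for all $i$ and $s$. It is a \emph{permutation} ROBP if $B_i(\cdot,0)$ and $B_i(\cdot,1)$ are bijections for all $i$. Permutation ROBPs are regular.
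\end{definition}

Braverman, Rao, Raz and Yehudayoff \cite{BRRY14} showed that the INW generator fools regular ROBPs with seed length
\begin{equation}\label{eq:brry}
O\big(\log(n)(\log(w)+\log\log(n)+\log(1/\eps))\big).
\end{equation}
This has remained the best PRG for narrow regular programs, and the analysis was recently shown to be optimal for that generator \cite{HS26}. For permutation ROBPs, Cohen, Doron and Goldgraber \cite{CDG26} obtained $O(\log(n)\log(w/\eps))$, which no spectral analysis of the INW generator can improve \cite{HPV24}. At error $1/n$ all of these bounds are $\Omega(\log^2 n)$, even for permutation ROBPs of constant width. Doron and Hoza \cite{DH25} discuss this case and its consequences.

\subsection{Error reduction for regular branching programs}
Chen, Hoza, Lyu, Tal and Wu \cite{CHLTW23} showed how to reduce the error of (\ref{eq:brry}) using weights. They obtained seed length $\tilde O(\log(n)(\log(w)+\sqrt{\log(1/\eps)})+\log(1/\eps))$, and Chattopadhyay and Liao \cite{CL24} gave a simpler proof by a binary recursion. Two independent works then trimmed the hidden factors.

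\begin{theorem}[\cite{CW26a,CT25}]\label{thm:previous}
There is an explicit $\eps$-WPRG for regular ROBPs of length $n$ and width $w$ with seed length
\[O\Big(\log(n)\Big(\log(w)+\log\log(n)+\sqrt{\log(1/\eps)}\Big)+\log(1/\eps)\Big).\]
\end{theorem}

The square root comes from balancing two costs. A base PRG with error $2^{-g}$ costs $\Theta(g)$ bits at each of $\log(n)$ levels. Reaching error $\eps$ then takes about $\log(1/\eps)/g$ corrections, and naming the position of each costs $\log(n)$ bits. The same term $\log(n)\sqrt{\log(1/\eps)}$ appears in the WPRGs for permutation ROBPs of unbounded width with a single accept state \cite{CHLTW23,CL24,CW26a}.

\subsection{Our contribution}
We improve Theorem~\ref{thm:previous} for narrow programs, including all programs of constant width. Throughout, $\alpha\in(0,1)$ is an arbitrary fixed constant, on which the $O(\cdot)$ notation may depend, and we take $n\ge4$ and $0<\eps\le1/2$.

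\begin{theorem}\label{thm:WPRG}
For $w\le\log^{1-\alpha}(n)$, there is an explicit $\eps$-WPRG for regular ROBPs of length $n$ and width $w$ with seed length
\[O\Bigg(\log(n)\Bigg(1+\sqrt{\frac{\log(1/\eps)}{\log\log(n)}}\Bigg)+\log(1/\eps)\Bigg).\]
\end{theorem}

This is asymptotically shorter than Theorem~\ref{thm:previous} whenever $\log(1/\eps)=o(\log^2n)$. For $\log(1/\eps)=\Omega(\log^2n)$, both bounds are $O(\log(1/\eps))$. At error $1/\poly(n)$, the seed length drops from $O(\log^{3/2}n)$ to $O(\log^{3/2}(n)/\sqrt{\log\log(n)})$. The gain comes from a new base generator, which needs no weights.

\begin{theorem}\label{thm:PRG}
For $w\le\log^{1-\alpha}(n)$, there is an explicit $\eps$-PRG for regular ROBPs of length $n$ and width $w$ with seed length
\[O\left(\log(n)\left(1+\frac{\log(1/\eps)}{\log\log(n)}\right)\right).\]
\end{theorem}

For these widths, Theorem~\ref{thm:PRG} saves a factor of $\log\log(n)$ over (\ref{eq:brry}) at every error. For $\eps\ge1/\polylog(n)$ the seed length is $O(\log n)$, which is optimal.\footnote{If a PRG or WPRG has fewer than $n$ outputs, some nonempty parity vanishes on all of them. Parities are regular ROBPs of width $2$.} To our knowledge, this was not known for regular ROBPs even with constant width and constant error. For $\eps=1/\poly(n)$ the seed length is $o(\log^2n)$, which appears to be new even for permutation ROBPs of constant width.

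We can also drop the $\log\log(n)$ term for every width. For $w\le\sqrt{\log n}$ we use the two theorems above. For larger $w$, the term $\log(w)$ absorbs $\log\log(n)$ in (\ref{eq:brry}) and in Theorem~\ref{thm:previous}.

\begin{corollary}
For every $w$, regular ROBPs have an explicit $\eps$-PRG with seed length $O(\log(n)\log(w/\eps))$ and an explicit $\eps$-WPRG with seed length $O(\log(n)(\log(w)+\sqrt{\log(1/\eps)})+\log(1/\eps))$.
\end{corollary}

Finally, we show that the saving in Theorem~\ref{thm:WPRG} is unavailable to any method that also handles unbounded-width permutation programs.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and $(\log\log n)^2\le\log(1/\eps)\le n^{1/4}$. Every $\eps$-WPRG, explicit or not, for permutation ROBPs of length $n$ and unbounded width with a single accept state has seed length $\Omega(\log(n)\sqrt{\log(1/\eps)})$.
\end{theorem}

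Cheng and Wu \cite{CW26a} achieve $O(\log(n)(\log\log(n)+\sqrt{\log(1/\eps)})+\log(1/\eps))$ for this class. Their bound is therefore tight for $(\log\log n)^2\le\log(1/\eps)\le\log^2 n$. A lower bound for unweighted PRGs in this model was proved by Hoza, Pyne and Vadhan \cite{HPV21}.

\begin{remark}
For $w\ge\log(n)$ we do not improve on earlier work. Regular ROBPs of width $O(nw)$ simulate all ROBPs of width $w$ \cite{LPV23}, so extending Theorem~\ref{thm:PRG} to polynomial width would improve Nisan's generator for general programs. We also do not address the non-black-box results of \cite{CHLTW23,CL24}.
\end{remark}

\subsection{Organization}
Section~\ref{sec:setup} sets up an error expansion shared by both constructions and outlines the proofs. Theorems~\ref{thm:PRG}, \ref{thm:WPRG} and~\ref{thm:lower} are proved in Sections~\ref{sec:PRG}, \ref{sec:WPRG} and~\ref{sec:lower}, respectively.

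\section{General Setup and Proof Overview}\label{sec:setup}
\paragraph{Notation.} Logarithms are in base $2$, and $L:=\log(n)$. We assume that $n$ exceeds a constant depending on $\alpha$, since otherwise a generator can output its seed. We write $(a,b]$ for $\{a+1,\dots,b\}$ and $\circ$ for concatenation. The norm $\norm{\cdot}$ of a matrix is its largest absolute row sum. It is sub-multiplicative, and stochastic matrices have norm $1$.

\subsection{ROBPs and matrices}
Fix a regular ROBP $B$ of length $N$ and width $w$. Appending identity transitions preserves regularity, so we may increase the length when convenient. For $x\in\bits{b-a}$, let $\bM_{a..b}(x)$ be the $0/1$ matrix whose $[s,s']$ entry is $1$ exactly when $B_{a+1},\dots,B_b$ lead from $s$ to $s'$ on input $x$. Let $\bM_{a..b}:=\Ex_x[\bM_{a..b}(x)]$, with $\bM_{a..a}$ the identity. Then $\bM_{a..b}\bM_{b..b'}=\bM_{a..b'}$.

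If $\est$ and $\eacc$ are the indicator vectors of the start state and of the accept set, then $B(x)=\est^\top\bM_{0..N}(x)\eacc$. Moreover, $|\est^\top\mathbf A\eacc|\le\norm{\mathbf A}$ for every matrix $\mathbf A$.

Regularity enters only through the following weight bound. Appendix~\ref{app:weight} reproduces its proof.

\begin{lemma}[\cite{BRRY14}]\label{lem:weight}
For every $b\le N$ and $s^*\in[w]$,
\[\sum_{i=1}^b\ \max_{s\in[w],\,\sigma\in\{0,1\}}\big|\bM_{i..b}[B_i(s,\sigma),s^*]-\bM_{i-1..b}[s,s^*]\big|\le2w.\]
\end{lemma}

\subsection{Recursion}\label{sec:recursion}
Let $N=m^T$ with $m\ge2$ and $T\ge1$. The \emph{nodes at level $t$}, for $0\le t\le T$, are the intervals $(jm^t,(j+1)m^t]\subseteq(0,N]$. They form an $m$-ary tree whose leaves are at level $0$. We write a node as $v=(\ell_v,r_v]$, and its children from left to right as $v^{(1)},\dots,v^{(m)}$. We abbreviate $\bM_{\ell_v..r_v}$ to $\bM_v$, and write $v<v'$ if $r_v\le\ell_{v'}$.

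Suppose that each node $v$ is given a distribution on $\bits{|v|}$, and that the leaves are given the uniform distribution. Let $\hM_v$ be the expectation of $\bM_v(x)$ under the distribution of $v$. The \emph{local error} of an internal node is
\[\bD_v:=\hM_v-\hM_{v^{(1)}}\cdots\hM_{v^{(m)}}.\]
The maximal nodes contained in an interval $(a,b]$ partition it. Let $\bP_{a..b}$ be the product of their matrices $\hM_v$ from left to right, with $\bP_{a..a}$ the identity. This is a stochastic matrix, and $\bP_{0..N}=\hM_{\mathrm{root}}$. Such products are the shortcut approximations of \cite{CHLTW23,CL24}. The next identity is a telescoping sum, which we verify in Appendix~\ref{app:identity}. Sums over $v$ always range over internal nodes.

\begin{lemma}\label{lem:identity}
For $0\le a\le b\le N$,
\[\bP_{a..b}-\bM_{a..b}=\sum_{v\subseteq(a,b]}\bP_{a..\ell_v}\bD_v\bM_{r_v..b}=\sum_{v\subseteq(a,b]}\bM_{a..\ell_v}\bD_v\bP_{r_v..b}.\]
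\end{lemma}

These sums can have $\Theta(N/m)$ terms, but their total size is controlled by
\[W:=2w^4T.\]

\begin{lemma}\label{lem:coeff}
For each $b\le N$ there are matrices $\bC_{v,s,s',b}$, which do not depend on the chosen distributions, such that for every internal $v\subseteq(0,b]$,
\[\bD_v\bM_{r_v..b}=\sum_{s,s'}\bD_v[s,s']\,\bC_{v,s,s',b},\qquad\text{and}\qquad\sum_{v\subseteq(0,b]}\sum_{s,s'}\norm{\bC_{v,s,s',b}}\le W.\]
\end{lemma}
\begin{proof}
Call $s'$ \emph{reachable} from $s$ if $\bM_v[s,s']>0$. In that case, let $\bC_{v,s,s',b}$ have $\bM_{r_v..b}[s',\cdot]-\bM_{\ell_v..b}[s,\cdot]$ as row $s$ and zeros elsewhere. Otherwise let it be zero.

The matrix $\bD_v$ is a difference of two averages of matrices $\bM_v(x)$. Hence its rows sum to zero, and $\bD_v[s,s']=0$ unless $s'$ is reachable from $s$. This gives the identity.

For the bound, telescope along a path from $s$ to $s'$. This shows that the entry $[s,s^*]$ of $\bC_{v,s,s',b}$ is at most, in absolute value, the sum of the terms of Lemma~\ref{lem:weight} with $i\in v$. The nodes of one level are disjoint, so a level contributes at most $2w$ for each of the $w^3$ triples $(s,s',s^*)$. There are $T$ levels of internal nodes.
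\end{proof}

\subsection{Proof overview}
For Theorem~\ref{thm:PRG} we aim at error $L^{-k}$ with $O(kL)$ seed bits. As in Nisan's generator, a symbol is passed down a tree. Each node has a table that expands its symbol into one symbol per child. We take the arity to be $m=L^{\Omega(1)}$, so there are only $O(L/\log L)$ levels, and we can afford $O(k\log L)$ fresh bits for all the tables of one level.

Because $W=\polylog(n)$, an alphabet of size $\polylog(n)$ makes a typical local error much smaller than $1/W$. We may then stop the error expansion at order $k$. It remains to show that products of at most $k$ local errors, and their squares, behave as they would for random tables.

These products are combinations of tests that look at just $2k$ table entries, each through a program of length $m$. After cutting each symbol into a constant number of pieces, such a program is described by $O(L)$ bits. So only $2^{O(kL)}$ tests are possible, and a sampler with an outer seed of $O(kL)$ bits is accurate on \emph{all} of them at once. The tests arising at one level depend on the lower levels, and thereby on the outer seed. This does no harm, because that seed is good for every test. We therefore pay for the outer seed once, and each level pays only for short inner seeds.

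For Theorem~\ref{thm:WPRG}, we apply $k$ corrections to this generator, at a cost of $O(kL)$ bits, and reach error $L^{-k(k+1)}$.

Several ingredients are borrowed. Reusing one long seed with many short ones goes back to \cite{NZ96,Arm98}. Saks and Zhou \cite{SZ99} reuse a seed across levels, but they remove the resulting dependence by rounding matrices, which a generator cannot do. An $m$-ary tree with a separate sampler seed at each level appears in the non-black-box algorithms of \cite{CW26b}. Moment bounds under limited independence are used in a similar spirit in \cite{GMRTV12,GY20,FK18}. Section~\ref{sec:WPRG} follows the error reduction of \cite{CHLTW23,CL24}, implemented with the sampler technique of \cite{Hoz21} and a WPRG for short programs, much as in \cite{CT25,CW26a}. The new step is the reduction to a family of tests small enough for one outer seed to serve every level.

\subsection{Small-space computation}
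We compose a constant number of space-bounded algorithms in the usual way, recomputing bits of intermediate outputs on demand. The space bounds then add up to within a constant factor. We also need a space-efficient sampler.

\begin{lemma}[\cite{RVW01,Gol11}, as stated in \cite{CL20}]\label{lem:sampler}
For every $R\in\mathbb N$ and $\zeta,\beta\in(0,1/4]$ there is a function $\Samp:\bits{d_{\mathrm{out}}}\times\bits{d_{\mathrm{in}}}\to\bits R$ with
\[d_{\mathrm{out}}=R+O(\log(1/\zeta)+\log(1/\beta)),\qquad d_{\mathrm{in}}=O(\log(1/\zeta)+\log\log(1/\beta)),\]
such that for every $f:\bits R\to[0,1]$,
\[\Pr_X\Big[\big|\Ex_y[f(\Samp(X,y))]-\Ex[f]\big|>\zeta\Big]\le\beta.\]
It is computable in space $O(R+\log(1/\zeta)+\log(1/\beta))$. We call $\zeta$ its \emph{accuracy} and $\beta$ its \emph{failure probability}.
\end{lemma}

\section{PRG for regular ROBPs}\label{sec:PRG}
Fix an integer $k\ge1$ and $w\le L^{1-\alpha}$. Set
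\[p:=\lceil(\alpha/3)\log L\rceil,\qquad m:=2^p,\qquad T:=\lceil L/p\rceil,\qquad N:=m^T,\]
and pad $B$ to length $N\ge n$. Then $m\le2L^{\alpha/3}$, $\log N\le 2L$ and $T=O(L/\log L)$. Also $T\le L$, so $W\le2L^5$. Define
\[\Gamma:=\bits p,\qquad c:=\lceil\log(64L^{12})/p\rceil,\qquad\Sigma:=\Gamma^c,\qquad\delta:=\tfrac12(4|\Sigma|)^{-k}.\]
Note that $c=O(1)$, $|\Sigma|=L^{O(1)}$, $\log(1/\delta)=O(k\log L)$, and
\begin{equation}\label{eq:sigma}
W/\sqrt{|\Sigma|}\le1/(4L).
\end{equation}

\subsection{Pseudorandom tables}
\begin{definition}
Let $Z:=[N]\times\Sigma$ be the set of \emph{cells}. A \emph{table} over an alphabet $\Lambda$ is a function $h:Z\to\Lambda^m$. A \emph{test} over $\Lambda$ is a function
\[F(h)=\prod_{j=1}^{2k}f_j(h(z_j)),\]
where $z_1,\dots,z_{2k}$ are cells, not necessarily distinct, and each $f_j$ is an arbitrary ROBP of length $m$ and width $w$ over $\Lambda$.
\end{definition}

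The constant $1$ is such an ROBP, so products with fewer factors are also tests.

\begin{lemma}\label{lem:tables}
There is a map $(X,y)\mapsto H(X,y)$ into tables over $\Sigma$, where $X$ has $O(kL)$ bits and $y$ has $O(k\log L)$ bits, with the following properties. Each entry of $H(X,y)$ is computable in space $O(kL)$. All but a $(4L)^{-k}$ fraction of the strings $X$ are \emph{good}, meaning that for every test $F$ over $\Sigma$,
\[\Big|\Ex_y[F(H(X,y))]-\Ex_h[F(h)]\Big|\le\delta,\]
where $h$ is a uniformly random table.
\end{lemma}
\begin{proof}
We first handle the smaller alphabet $\Gamma$. Since $|\Gamma|=m$, an ROBP of length $m$ and width $w$ over $\Gamma$ is described by
\[O(m^2w\log(2w))=O(L^{1-\alpha/3}\log L)=O(L)\]
bits. A cell is also described by $O(L)$ bits. So the number $\mathcal N$ of tests over $\Gamma$ is $2^{O(kL)}$.

Let $e:=\max\{\lceil\log|Z|\rceil,mp\}=O(L)$, and identify $Z$ with a subset of $\mathbb F_{2^e}$. A string $\omega$ of $R:=2ke$ bits specifies a polynomial of degree less than $2k$ over this field. Let $g_\omega(z)\in\Gamma^m$ be the first $mp$ bits of its value at $z$. For uniform $\omega$, the entries of $g_\omega$ are uniform and $2k$-wise independent. Hence every test has the same expectation on $g_\omega$ as on a uniform table.

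Take $\Samp$ from Lemma~\ref{lem:sampler} with output length $R$, accuracy $\delta/c$ and failure probability $(4L)^{-k}/\mathcal N$. Then $d_{\mathrm{out}}=O(kL)$ and $d_{\mathrm{in}}=O(k\log L)$. By a union bound, for all but a $(4L)^{-k}$ fraction of $X$, the table $g_{\Samp(X,y')}$ with uniform $y'$ fools every test over $\Gamma$ with error $\delta/c$. Fix such an $X$.

Now let $y=(y^1,\dots,y^c)$ consist of $c$ inner seeds, and put $g^i:=g_{\Samp(X,y^i)}$. Define the $j$-th symbol of $H(X,y)(z)$ to be $(g^1(z)_j,\dots,g^c(z)_j)\in\Sigma$. Consider a test over $\Sigma$, and fix all of the $c$ tables except $g^i$ to arbitrary values. Each factor of the test becomes an ROBP of length $m$ and width $w$ over $\Gamma$ that reads one entry of $g^i$. So the test becomes a test over $\Gamma$. Replacing $g^1,\dots,g^c$ by independent uniform tables one at a time thus changes its expectation by at most $c\cdot\delta/c$. Hence $X$ is good.

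An entry of $H(X,y)$ is computed by $c$ evaluations of the sampler and of a polynomial, which takes space $O(kL)$.
\end{proof}

\subsection{The tree generator}
Given $X$ and $y_1,\dots,y_T$, let $h_t:=H(X,y_t)$. We define $G_v:\Sigma\to\bits{|v|}$ for each node $v$. For a leaf, $G_v(u)$ is the first bit of $u$. For a node at level $t\ge1$,
\[G_v(u):=G_{v^{(1)}}(u_1)\circ\dots\circ G_{v^{(m)}}(u_m),\qquad\text{where }(u_1,\dots,u_m):=h_t(r_v,u).\]
Different nodes of one level use disjoint sets of cells.

We apply Section~\ref{sec:recursion} with the distribution of $G_v(u)$ for uniform $u\in\Sigma$. Fix a good $X$. The matrices $\hM_v$, $\bD_v$ and $\bP_{a..b}$ are now random variables determined by $y_1,\dots,y_T$, while the matrices $\bC_{v,s,s',b}$ are fixed. For a triple $\pi=(v,s,s')$ with $v$ internal, write $\xi_\pi:=\bD_v[s,s']\in[-1,1]$.

\begin{lemma}\label{lem:moments}
Let $1\le j\le k$, and let $\pi_1,\dots,\pi_j$ be triples with distinct nodes. Then
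\[\Big|\Ex\big[\xi_{\pi_1}\cdots\xi_{\pi_j}\big]\Big|\le2^j\delta\qquad\text{and}\qquad\Ex\big[\xi_{\pi_1}^2\cdots\xi_{\pi_j}^2\big]\le|\Sigma|^{-j}.\]
\end{lemma}
\begin{proof}
Consider a level $t$ that contains $a\ge1$ of the nodes, and fix $y_1,\dots,y_{t-1}$ arbitrarily. This fixes $G_v$ and $\bD_v$ for all nodes below level $t$. For a triple $\pi=(v,s,s')$ at level $t$, define
\[f_\pi(u_1,\dots,u_m):=\bM_v\big(G_{v^{(1)}}(u_1)\circ\dots\circ G_{v^{(m)}}(u_m)\big)[s,s'].\]
This is an ROBP of length $m$ and width $w$ over $\Sigma$. Its mean is $\mu_\pi=(\hM_{v^{(1)}}\cdots\hM_{v^{(m)}})[s,s']$. Therefore
\begin{equation}\label{eq:xi}
\xi_\pi=\frac1{|\Sigma|}\sum_{u\in\Sigma}\big(f_\pi(h_t(r_v,u))-\mu_\pi\big).
\end{equation}

Let $\Pi_t$ be the product of the $a$ variables $\xi_{\pi_i}$ at level $t$. Expanding (\ref{eq:xi}) writes $\Pi_t$ as a linear combination of tests applied to $h_t$, whose coefficients have total absolute value at most $2^a$. The same holds for $\Pi_t^2$ with $4^a$ in place of $2^a$, because $2a\le2k$.

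If $h_t$ were uniform, the $a$ variables would be independent, each with mean $0$ and variance at most $1/(4|\Sigma|)$. Since $X$ is good for every test, and $y_t$ is independent of $y_1,\dots,y_{t-1}$, we get
\begin{align}
\big|\Ex[\Pi_t\mid y_1,\dots,y_{t-1}]\big|&\le2^a\delta,\label{eq:first}\\
\Ex[\Pi_t^2\mid y_1,\dots,y_{t-1}]&\le(4|\Sigma|)^{-a}+4^a\delta\le|\Sigma|^{-a}.\label{eq:second}
\end{align}

For the first claim, apply (\ref{eq:first}) at the highest level that contains one of the nodes. The other factors are determined by the conditioning and lie in $[-1,1]$. For the second claim, apply (\ref{eq:second}) to each occupied level in turn, from the highest to the lowest.
\end{proof}

\begin{lemma}[main]\label{lem:PRG-main}
For every good $X$, $\ \big\lVert\Ex_{y_1,\dots,y_T}[\hM_{\mathrm{root}}]-\bM_{0..N}\big\rVert\le2(4L)^{-k}$.
\end{lemma}
\begin{proof}
A \emph{chain} of length $j$ is a sequence $\chi=(\pi_1,\dots,\pi_j)$ of triples whose nodes satisfy $v_1<\dots<v_j$. Define
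\[\ell_\chi:=\ell_{v_1},\qquad\xi_\chi:=\xi_{\pi_1}\cdots\xi_{\pi_j},\qquad\bC_\chi:=\bC_{\pi_1,\ell_{v_2}}\cdots\bC_{\pi_{j-1},\ell_{v_j}}\bC_{\pi_j,N}.\]
Summing over $\pi_1$, then over $\pi_2$, and so on, Lemma~\ref{lem:coeff} gives $\sum_{|\chi|=j}\norm{\bC_\chi}\le W^j$.

By Lemmas~\ref{lem:identity} and~\ref{lem:coeff}, for every $b$,
\[\bP_{0..b}=\bM_{0..b}+\sum_{\pi=(v,s,s'):\ v\subseteq(0,b]}\xi_\pi\,\bP_{0..\ell_v}\bC_{\pi,b}.\]
Start with $b=N$, and substitute this formula for the leading factor $\bP$ a further $k-1$ times. We obtain
\[\hM_{\mathrm{root}}-\bM_{0..N}=\sum_{j=1}^{k-1}\sum_{|\chi|=j}\xi_\chi\,\bM_{0..\ell_\chi}\bC_\chi+\sum_{|\chi|=k}\xi_\chi\,\bP_{0..\ell_\chi}\bC_\chi.\]

In the first sum only $\xi_\chi$ is random, and $|\Ex[\xi_\chi]|\le2^j\delta$ by Lemma~\ref{lem:moments}. In the second sum $\norm{\bP_{0..\ell_\chi}}=1$ always, and $\Ex|\xi_\chi|\le|\Sigma|^{-k/2}$ by Lemma~\ref{lem:moments} and Cauchy--Schwarz. So the norm of the expectation is at most
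\[\sum_{j=1}^{k-1}(2W)^j\delta+W^k|\Sigma|^{-k/2}\le(2W)^k\delta+\big(W/\sqrt{|\Sigma|}\big)^k\le2\big(W/\sqrt{|\Sigma|}\big)^k.\]
The lemma follows from (\ref{eq:sigma}).
\end{proof}

\subsection{Final PRG construction}
\begin{proof}[Proof of Theorem~\ref{thm:PRG}]
Take $k:=\lceil\log(1/\eps)/\log L\rceil$. The generator acts as follows.
\begin{enumerate}
\item Read the seed as $(X,y_1,\dots,y_T,u)$ with $u\in\Sigma$.
\item Output the first $n$ bits of $G_{\mathrm{root}}(u)$.
\end{enumerate}
Given $X,y_1,\dots,y_T$, the program accepts with probability $\est^\top\hM_{\mathrm{root}}\eacc$. Good strings $X$ contribute error at most $2(4L)^{-k}$ by Lemma~\ref{lem:PRG-main}. The remaining strings contribute at most $(4L)^{-k}$. The total is at most $L^{-k}\le\eps$.

The seed length is $O(kL)+T\cdot O(k\log L)+\log|\Sigma|=O(kL)$, as claimed. To compute an output bit, walk from the root to its leaf, storing only the current node and symbol. Each step evaluates one table entry, so the space is $O(kL)$.
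\end{proof}

\section{WPRG for regular ROBPs}\label{sec:WPRG}
Pad $n$ to a power of $2$. In this section we use Section~\ref{sec:recursion} with the binary tree, so $m=2$, $N=n$, $T=L$ and $W=2w^4L$. For $k\ge1$, define
\begin{equation}\label{eq:R}
\bR_k:=\sum_{j=0}^k(-1)^j\sum_{v_1<\dots<v_j}\bP_{0..\ell_{v_1}}\bD_{v_1}\bP_{r_{v_1}..\ell_{v_2}}\bD_{v_2}\cdots\bD_{v_j}\bP_{r_{v_j}..n},
\end{equation}
where the term for $j=0$ is $\bP_{0..n}$. The following lemma is a form of the error reduction in \cite{CHLTW23,CL24}. We prove it so that it applies to our base matrices.

\begin{lemma}[main]\label{lem:WPRG-main}
Let $0<\gamma\le1$ and $\eta:=\gamma/(6wW)$. Suppose that for every node $v$, all entries of $\hM_v-\bM_v$ have absolute value at most $\eta$. Then $\norm{\bR_k-\bM_{0..n}}\le\gamma^{k+1}$.
\end{lemma}
\begin{proof}
We have $\lVert\hM_{v^{(1)}}\hM_{v^{(2)}}-\bM_v\rVert\le2w\eta$, so the entries of $\bD_v$ have absolute value at most $3w\eta$. By Lemma~\ref{lem:coeff}, for every $b$,
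\begin{equation}\label{eq:half}
\sum_{v\subseteq(0,b]}\norm{\bD_v\bM_{r_v..b}}\le3w\eta W=\gamma/2.
\end{equation}

Let $\theta:=\max_b\sum_{v\subseteq(0,b]}\norm{\bD_v\bP_{r_v..b}}$. The second identity of Lemma~\ref{lem:identity} gives
\[\bD_v\bP_{r_v..b}=\bD_v\bM_{r_v..b}+\sum_{v'\subseteq(r_v,b]}\big(\bD_v\bM_{r_v..\ell_{v'}}\big)\big(\bD_{v'}\bP_{r_{v'}..b}\big).\]
Take norms and sum over $v$. In the double sum, apply (\ref{eq:half}) for each fixed $v'$. This yields $\theta\le\gamma/2+(\gamma/2)\theta$, so $\theta\le\gamma$.

The same identity also says that $\bM_{0..b}=\bP_{0..b}-\sum_{v\subseteq(0,b]}\bM_{0..\ell_v}\bD_v\bP_{r_v..b}$. Applying it $k+1$ times to the leading factor $\bM$, we get
\[\bM_{0..n}-\bR_k=(-1)^{k+1}\sum_{v_1<\dots<v_{k+1}}\bM_{0..\ell_{v_1}}\big(\bD_{v_1}\bP_{r_{v_1}..\ell_{v_2}}\big)\cdots\big(\bD_{v_{k+1}}\bP_{r_{v_{k+1}}..n}\big).\]
Summing norms over $v_1,v_2,\dots$ in this order bounds the right side by $\theta^{k+1}$.
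\end{proof}

\subsection{Final WPRG construction}
We first expand $\bR_k$ by substituting $\bD_v=\hM_v-\hM_{v^{(1)}}\hM_{v^{(2)}}$ into (\ref{eq:R}). A term is named by $j\le k$ internal nodes $v_1<\dots<v_j$, each with a bit that selects one of these two summands. There are $n-1$ internal nodes. So, padding with blanks, we can encode each term by a unique string of $k$ symbols from an alphabet of size $2n$. With $J:=(2n)^k$, this gives
\begin{equation}\label{eq:terms}
\bR_k=\sum_{\tau\in[J]}\sigma_\tau\prod_{v\in\mathcal P_\tau}\hM_v.
\end{equation}
Here $\sigma_\tau\in\{-1,0,1\}$, and $\mathcal P_\tau$ is a partition of $(0,n]$ into nodes, multiplied from left to right. A string that encodes no term gets $\sigma_\tau=0$ and the partition consisting of the root.

An interval has at most $2L$ maximal nodes, so $|\mathcal P_\tau|\le\nu:=2k+2(k+1)L$. Both $\sigma_\tau$ and the nodes of $\mathcal P_\tau$ can be computed from $\tau$ in space $O(kL)$.

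\begin{proof}[Proof of Theorem~\ref{thm:WPRG}]
Write $K:=\log(1/\eps)$. If $K>L^2$, Theorem~\ref{thm:hoza} already gives seed length $O(K)$. So assume $K\le L^2$, and set
\[k:=\big\lceil\sqrt{K/\log L}\,\big\rceil\le L,\qquad\gamma:=L^{-k},\qquad\eta:=\gamma/(6wW),\qquad\beta:=\eps/(4Jnw^2).\]
Then $\gamma^{k+1}\le2^{-K}L^{-k}\le\eps/4$. Also $\log(1/\eta)=O(k\log L)$ and $\log(1/\beta)=O(kL+K)=O(L^2)$.

Let $G_0$ be the PRG of Theorem~\ref{thm:PRG} with error $\eta/2$. Its seed length is $O(kL)$. Let $\Samp$ be a sampler into the seeds of $G_0$, with accuracy $\eta/2$ and failure probability $\beta$. Its outer seed $X$ has $O(kL+K)$ bits, and its inner seed has $q=O(k\log L)$ bits.

For an internal node $v$, let $g_{X,v}(y)$ be the first $|v|$ bits of $G_0(\Samp(X,y))$. For a leaf, let it be the first bit of $y$. Define $\hM_v:=\Ex_y[\bM_v(g_{X,v}(y))]$.

Each function $x\mapsto\bM_v(x)[s,s']$ is a regular ROBP of width $w$, which we can pad to length $n$. So $G_0$ fools it with error $\eta/2$. By a union bound over the internal nodes and the pairs $(s,s')$, the hypothesis of Lemma~\ref{lem:WPRG-main} holds except with probability $nw^2\beta=\eps/(4J)$ over $X$.

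Next, if $\mathcal P_\tau$ consists of $v_1<\dots<v_a$, define $\Psi_{X,\tau}:(\bits q)^\nu\to\bits n$ by
\[\Psi_{X,\tau}(y_1,\dots,y_\nu):=g_{X,v_1}(y_1)\circ\dots\circ g_{X,v_a}(y_a).\]
The function $B(\Psi_{X,\tau}(\cdot))$ has expectation $\est^\top\hM_{v_1}\cdots\hM_{v_a}\eacc$. It is computed by an ROBP of length $\nu q$ and width $w2^q$, which stores a state of $B$ and the bits of the current block $y_i$.

Let $(G_1,\rho_1)$ be the WPRG of Theorem~\ref{thm:hoza} for such programs, with error $\eps/(4J)$. Since $\nu q=L^{O(1)}$, its seed length is
\[O\big(\log(L)\cdot k\log(L)+\log(J/\eps)\big)=O(kL+K).\]
Our WPRG acts as follows.
\begin{enumerate}
\item Read the seed as $(X,\tau,z)$, where $\tau\in[J]$ and $z$ is a seed of $G_1$.
\item Output the string $\Psi_{X,\tau}(G_1(z))$ with weight $J\sigma_\tau\rho_1(z)$.
\end{enumerate}

For every fixed $X$, equation (\ref{eq:terms}) shows that the weighted average of $B$ over $(\tau,z)$ is within $J\cdot\eps/(4J)=\eps/4$ of $\est^\top\bR_k\eacc$. When the hypothesis of Lemma~\ref{lem:WPRG-main} holds, $\norm{\bR_k-\bM_{0..n}}\le\eps/4$. Otherwise, this norm is still at most $J+1\le2J$ by (\ref{eq:terms}). The total error is therefore at most
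\[\frac\eps4+\frac\eps4+\frac{\eps}{4J}\cdot2J=\eps.\]

The seed length is $O(kL+K)=O(L(1+\sqrt{K/\log L})+K)$. Each component is computable in space $O(kL+K)$, and hence so is their composition.
\end{proof}

\section{Lower Bound for Unbounded-Width Permutation ROBPs}\label{sec:lower}
Call a permutation ROBP with a single accept state \emph{simple}. The constant $1$ is simple. A product of simple programs is simple, since we can run them in parallel on the product of their state spaces. We will build a short signed sum of simple programs that vanishes on all outputs of a given generator but has large expectation.

The building block is the matching test of Hoza, Pyne and Vadhan \cite{HPV21}.

\begin{lemma}\label{lem:matching}
Let $\mathcal E\subseteq\bits e\times\bits e$ be a bipartite graph of maximum degree at most $A$. The function that checks whether two given adjacent $e$-bit blocks of the input form an edge of $\mathcal E$ is a sum of at most $A$ simple programs.
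\end{lemma}
\begin{proof}
By K\H{o}nig's edge-coloring theorem, $\mathcal E$ is a disjoint union of at most $A$ matchings. For one matching $\mu$, use the states $\bits e\times\{0,1\}$, and let $(0^e,0)$ be both the start state and the accept state.

XOR the first block into the first component. Then apply a permutation that sends $(z,0)$ to $(\mu(z),0)$ if $z$ is matched, and to $(z,1)$ if it is not. Such a permutation exists because this partial map is injective, and it can be merged into the preceding transition. Finally, XOR the second block into the first component. All other transitions are the identity.
\end{proof}

Let $d$ be an integer with $L\le d\le n^{1/4}$, and set $D:=\lfloor L/4\rfloor$ and $a:=\lceil4d/D\rceil$. A \emph{segment} is an interval of $2^Dd$ input positions. We view it as a binary tree of depth $D$ whose leaves are blocks of $d$ bits.

\begin{lemma}[main]\label{lem:cover}
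For every segment and every nonempty $S\subseteq\bits n$ with $|S|\le2^d$, there is a function $\phi:\bits n\to\{0,1\}$ such that
\begin{itemize}
\item $\phi$ is a sum of at most $D2^a$ simple programs;
\item $\Ex[\phi]\le D2^{-d}$;
\item $\phi(x)=1$ for all but a $2^{-D/8}$ fraction of the strings $x\in S$.
\end{itemize}
\end{lemma}
\begin{proof}
For a node $v$, let $x_v$ be the restriction of $x$ to $v$, and let $\mathrm{cnt}_v(x)$ be the number of $x'\in S$ with $x'_v=x_v$. Call an internal node $v$ \emph{tight} for $x$ if $\mathrm{cnt}_v(x)\ge1$ and both children $v'$ satisfy $\mathrm{cnt}_{v'}(x)\le2^a\mathrm{cnt}_v(x)$. This property depends only on $x_v$.

Fix $x\in S$. Along any root-to-leaf path the counts are nondecreasing and lie in $[1,2^d]$. Mark one child of every internal node. At a node that is not tight, choose a child whose count is larger by a factor of more than $2^a$. A path with no tight node then moves to a marked child at most $d/a\le D/4$ times.

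On a uniformly random path, the number of such moves is binomial with $D$ trials and probability $1/2$. By Hoeffding's inequality, the path has no tight node with probability at most $\exp(-D/8)\le2^{-D/8}$. Averaging over $x$, some fixed path has a tight node for all but a $2^{-D/8}$ fraction of $S$.

Let $v_1\subset\dots\subset v_D$ be the internal nodes of this path. Let $\phi_i(x)$ indicate that $v_i$ is tight for $x$ while $v_1,\dots,v_{i-1}$ are not. Then $\phi:=\sum_i\phi_i$ is Boolean and has the third property.

The function $\phi_i$ depends only on $x_{v_i}$, so it defines a bipartite graph between the values of the two halves of $v_i$. Fix the value of either half. Each edge at this vertex accounts for at least a $2^{-a}$ fraction of the strings of $S$ having that value, and different edges account for different strings. So the degree is at most $2^a$, and Lemma~\ref{lem:matching} gives the first property. Finally, the graph has at most $2^d$ edges and $|v_i|\ge2d$. Hence $\Ex[\phi_i]\le2^{-d}$.
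\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $K:=\log(1/\eps)$, and let $d$ be the larger of $\lceil L\rceil$ and the seed length. Since $K\ge(\log L)^2$ tends to infinity, it suffices to show that $d=\Omega(L\sqrt K)$. If $d>n^{1/4}$, this holds because $K\le n^{1/4}$. So assume $d\le n^{1/4}$.

Let $k:=\lfloor8d/D\rfloor+1=O(d/L)$, and fix any segment. Let $S_0$ be the set of outputs of the generator. For $j=1,\dots,k$, obtain $\phi_j$ by applying Lemma~\ref{lem:cover} to $S_{j-1}$, and let $S_j:=\{x\in S_{j-1}:\phi_j(x)=0\}$. If $S_{j-1}$ is empty, take $\phi_j=0$. Then $|S_k|\le2^{d-kD/8}<1$.

Thus $f:=\prod_{j=1}^k(1-\phi_j)$ vanishes on $S_0$, and its weighted average under the generator is $0$. On the other hand, $\Ex[f]\ge1-kD2^{-d}\ge1/2$.

Expanding the product writes $f$ as a signed sum of at most $(1+D2^a)^k$ simple programs, each of which is fooled with error $\eps$. Therefore $\eps(1+D2^a)^k\ge1/2$. Taking logarithms,
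\[K=O\left(\frac dL\left(\frac dL+\log L\right)\right).\]
This gives $d/L=\Omega(\min\{\sqrt K,\,K/\log L\})$, which is $\Omega(\sqrt K)$ because $K\ge(\log L)^2$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:weight}}\label{app:weight}
\begin{proof}
Let $\psi_i(s):=\bM_{i..b}[s,s^*]$ and $\Phi_i:=\sum_{s,s'}|\psi_i(s)-\psi_i(s')|$. Then $\Phi_b=2(w-1)$ and $\Phi_0\ge0$. Put $\kappa_i(s):=|\psi_i(B_i(s,0))-\psi_i(B_i(s,1))|$. Since $\psi_{i-1}(s)$ is the average of the two values $\psi_i(B_i(s,\sigma))$, the $i$-th term of the lemma equals $\frac12\max_s\kappa_i(s)$.

By regularity,
\[4\Phi_i=\sum_{s,s'}\sum_{\sigma,\sigma'}\big|\psi_i(B_i(s,\sigma))-\psi_i(B_i(s',\sigma'))\big|.\]
For $s\ne s'$, the inner sum is at least $4|\psi_{i-1}(s)-\psi_{i-1}(s')|$ by the triangle inequality. For $s=s'$, it equals $2\kappa_i(s)$. Hence $\Phi_i-\Phi_{i-1}\ge\frac12\sum_s\kappa_i(s)$, and summing over $i$ proves the lemma.
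\end{proof}

\section{Proof of Lemma~\ref{lem:identity}}\label{app:identity}
\begin{proof}
Begin with the partition of $(a,b]$ into its maximal nodes. Repeatedly replace the rightmost internal node of the partition by its children, until only leaves remain. The product of the matrices $\hM_v$ over the partition starts as $\bP_{a..b}$ and ends as $\bM_{a..b}$. Each internal node $v\subseteq(a,b]$ is replaced exactly once.

When $v$ is replaced, all nodes to its right are leaves, so their product is $\bM_{r_v..b}$. No node contained in $(a,\ell_v]$ has been replaced yet, because the partition has so far always contained $v$ or one of its ancestors. The nodes to the left of $v$ are therefore the maximal nodes of $(a,\ell_v]$, and their product is $\bP_{a..\ell_v}$.

So this step decreases the product by $\bP_{a..\ell_v}\bD_v\bM_{r_v..b}$. Summing over the steps gives the first identity. The second follows in the same way by always replacing the leftmost internal node.
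\end{proof}

\end{document}
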